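# Bernstein–Sato ideals of Schubert divisors and Gyoja's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Bernstein–Sato ideals of the Schubert divisors in every complex flag variety $G/P$. They are principal, and a generator is an explicit product of linear forms read off from the root system. This extends Kashiwara's formula from Borel subgroups to all parabolic subgroups. It also proves Gyoja's conjecture that $b$-functions govern the simplicity of scalar generalized Verma modules. We construct the operators in the functional equations, and show that the poles of the $p$-adic zeta function of a Schubert divisor give roots of its $b$-function. The proof is based on the Jantzen filtration and Gelfand–Kirillov dimension.

## 1. Introduction

Let $G$ be a connected, simply connected complex semisimple Lie group, with a maximal torus and a Borel subgroup $T\subset B$. Suppose that $P=LU\supset B$ is a proper parabolic subgroup. Let $\alpha_i$ $(i\in I)$ be the simple roots outside $L$, and $\varpi_i$ the corresponding fundamental weights. We set
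$$\mathfrak a^*:=\bigoplus_{i\in I}\mathbb C\varpi_i,\qquad \Lambda^+:=\bigoplus_{i\in I}\mathbb N\varpi_i ,$$
and regard $\mathfrak a^*$ as the space of characters of $\mathfrak p$.

For $\mu\in\Lambda^+$, let $V_\mu$ be the irreducible $G$-module with highest weight vector $v_\mu$. Let $v_\mu^*\in V_\mu^*$ be the weight vector with $\langle v_\mu^*,v_\mu\rangle=1$, and put
$$f^\mu(g):=\langle v_\mu^*,gv_\mu\rangle .$$
The functions $f_i:=f^{\varpi_i}$ cut out the Schubert divisors of $G/P$. For $G=SL_n$ they are principal minors. With $s=\sum s_i\varpi_i$ and $f^s=\prod f_i^{s_i}$, the *Bernstein–Sato ideal* is
$$\mathcal B_\mu:=\{b\in\mathbb C[s]:\ b(s)f^s\in\mathcal D(G)[s]\,f^{s+\mu}\},$$
where $\mathcal D(G)$ is the ring of algebraic differential operators on $G$. For maximal $P$ and $\mu=\varpi_i$, its monic generator is the $b$-function of the Schubert divisor.

We consider two problems.

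**Problem A.** Determine $\mathcal B_\mu$, and relate it to the reducibility of the scalar generalized Verma modules $M(\lambda):=U(\mathfrak g)\otimes_{U(\mathfrak p)}\mathbb C_\lambda$ $(\lambda\in\mathfrak a^*)$.

**Problem B.** Construct operators realizing the functional equations.

Bernstein–Sato ideals are nonzero [Sa], but need not be principal [BM]. For $P=B$, Kashiwara [Ka] found the $b$-functions through the universal Verma module. For abelian $U$, the relation between reducibility and the $b$-functions of prehomogeneous vector spaces was observed by Suga [Su], and explained by Wachi [Wa] and Kamita [Km]. Related $b$-functions of quiver semi-invariants were computed in [Sg, Lo]. For general $P$, Gyoja [Gy] conjectured that the $b$-functions of the $f^\mu$ decide whether $M(\lambda)$ is simple, and proved this under an antidominance assumption. We know of no earlier proof of the conjecture in general, and of no formula for $\mathcal B_\mu$ valid for all $P$.

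This article solves both problems for all $(G,P,\mu)$.

Our solution to Problem B resembles the matrix-valued F-method of Kobayashi, Kubo and Pevzner [KKP], which builds on [KP]. There an equivariant differential operator is encoded, by the algebraic Fourier transform of a Verma module, as a matrix-valued polynomial solving an *F-system*. The solution is normalized so that it does not vanish identically at special parameters, and it then satisfies factorization identities with explicit constants. We give a similar description of operators from a line bundle on $G/P$ to a line bundle tensored with $V_\mu^*$. The constant in the resulting factorization identity turns out to generate $\mathcal B_\mu$.

To state the results, let $\Sigma_L^+$ and $\Sigma(\mathfrak u)$ be the positive roots of $\mathfrak l$ and the roots of $\mathfrak u$. Their half sums are $\rho_L$ and $\rho_{\mathfrak u}\in\mathfrak a^*$, and $\rho=\rho_L+\rho_{\mathfrak u}$. For $\beta\in\Sigma(\mathfrak u)$ we write
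$$\beta^\vee|_{\mathfrak a^*}=j_\beta\gamma ,$$
where $j_\beta\in\mathbb N_+$ and the numbers $\langle\varpi_i,\gamma\rangle$ are coprime nonnegative integers. Let $\Sigma_\gamma$ be the set of roots with a given $\gamma$. We put
$$k_\beta(y):=j_\beta y+\langle\rho_L,\beta^\vee\rangle,\qquad p_\beta(k):=\prod_{\alpha\in\Sigma_L^+}\Big(1-k\,\frac{\langle\beta,\alpha^\vee\rangle}{\langle\rho_L,\alpha^\vee\rangle}\Big).$$
Thus $\langle s+\rho,\beta^\vee\rangle=k_\beta(\langle s+\rho_{\mathfrak u},\gamma\rangle)$. For $y\in\mathbb C$ we define
$$n_\gamma(y):=\sum_{\beta\in\Sigma_\gamma,\ k_\beta(y)\in\mathbb N_+}p_\beta(k_\beta(y)),\tag{1.1}$$
which vanishes unless $y\in\mathbb Q$, and
$$b_\mu(s):=\prod_\gamma\ \prod_{y\in\mathbb Q}\big(\langle s+\rho_{\mathfrak u},\gamma\rangle-y\big)^{\,n_\gamma(y+\langle\mu,\gamma\rangle)-n_\gamma(y)}.\tag{1.2}$$
Let $M(s+\mu)=\mathbb C[s]\otimes U(\mathfrak u^-)$ be the Verma module with coefficients in $\mathbb C[s]$, and $\mathbf 1$ its generator. Our F-system is the following condition on a linear map $\psi\colon V_\mu\to M(s+\mu)$:
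$$X\cdot\psi(v)=\psi(Xv)+s(X)\psi(v)\qquad(X\in\mathfrak p,\ v\in V_\mu).\tag{1.3}$$

**Theorem 1.1.** *Let $\mu\in\Lambda^+$. The exponents in (1.2) are nonnegative integers, and all but finitely many are zero. For $b\in\mathbb C[s]$ the following conditions are equivalent.*

1. *$b\in\mathcal B_\mu$.*
2. *The F-system (1.3) has a solution with $\psi(v_\mu)=b\,\mathbf 1$.*
3. *$b$ is divisible by $b_\mu$.*

**Corollary 1.2.** *If all coefficients of $\nu\in\Lambda^+$ are positive, the $b$-function of $f^\nu$ is $b_\nu(t\nu)$ up to a constant factor.*

Since $P$ is arbitrary, this covers every effective divisor supported on Schubert divisors.

The exponents are largely given by counting roots. Set
$$\sigma_\gamma(y):=\#\{\beta\in\Sigma_\gamma:k_\beta(y)=0\},\qquad \tau_\gamma(y):=\sum_{\beta\in\Sigma_\gamma,\ k_\beta(y)\in\mathbb Z}p_\beta(k_\beta(y)).$$

**Theorem 1.3.**

1. *The function $\tau_\gamma$ has period $1$. For $y\in\mathbb Q$ we have $n_\gamma(y)=0$ if $y\le0$, and $n_\gamma(y)=\tau_\gamma(y)-\sigma_\gamma(y)$ if $y\ge0$.*
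2. *Suppose $P$ is maximal. Write $\rho_{\mathfrak u}=c\varpi$ and omit the unique index $\gamma$. The $b$-function of the Schubert divisor is $\prod_y(s+c-y)^{e(y)}$, where*
$$e(y)=\begin{cases}\sigma(y)-\sigma(y+1)&(y\ge0),\\ \tau(y)-\sigma(y+1)&(-1<y<0),\\ 0&(y\le-1).\end{cases}$$

**Example 1.4.** For $P=B$ we have $j_\beta=1$ and $p_\beta=1$, and (1.2) is Kashiwara's polynomial
$$\prod_{\beta>0}\ \prod_{a=0}^{\langle\mu,\beta^\vee\rangle-1}(\langle s+\rho,\beta^\vee\rangle+a).$$
With Bourbaki's numbering, two further cases are (see Section 6.2)
$$\begin{aligned}G_2/P_2&:\quad (s+1)(s+\tfrac43)(s+\tfrac32)(s+\tfrac53),\\ E_6/P_3&:\quad (s+1)(s+2)(s+3)(s+\tfrac72)(s+4)^2 .\end{aligned}$$

We turn to Problem B. Let $R$ be the right regular action. Let $\mathcal S_\lambda$ be the sheaf of holomorphic functions $\varphi$ on $G$ with $R(X)\varphi=\lambda(X)\varphi$ for all $X\in\mathfrak p$. Choose dual bases $\{e_a\}$, $\{e_a^*\}$ of $V_\mu$, $V_\mu^*$.

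**Theorem 1.5.** *There is a unique solution $\psi_\mu$ of (1.3) with $\psi_\mu(v_\mu)=b_\mu\mathbf 1$, and every solution is a polynomial multiple of it. Its coefficients have no common factor. Write $\psi_\mu(e_a)=Y_a(s)\mathbf 1$ with $Y_a(s)\in\mathbb C[s]\otimes U(\mathfrak u^-)$. Then*
$$(D_\lambda\varphi)(g):=\sum_a\big(R(Y_a(\lambda))\varphi\big)(g)\;ge_a^*\tag{1.4}$$
*is a $G$-equivariant differential operator $\mathcal S_{\lambda+\mu}\to\mathcal S_\lambda\otimes V_\mu^*$, and*
$$\langle (D_\lambda\varphi)(g),gv_\mu\rangle=b_\mu(\lambda)\varphi(g),\qquad D_\lambda f^{\lambda+\mu}=b_\mu(\lambda)f^\lambda\,v_\mu^* .$$

We give two applications. The first is Gyoja's conjecture.

**Theorem 1.6.** *The following conditions on $\lambda\in\mathfrak a^*$ are equivalent.*

1. *$M(\lambda)$ is simple.*
2. *$b_\mu(\lambda-\mu)\neq0$ for all $\mu\in\Lambda^+$.*

The second is the assertion of the strong monodromy conjecture (see [Ig]) for the standard test function, with multiplicities. Let $\mathfrak o$ be the ring of integers of a $p$-adic field, and take the split form of $G$ over $\mathfrak o$.

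**Theorem 1.7.** *Suppose $P$ is maximal and $f=f^\varpi$. If $s_0$ is a pole of order $m$ of $Z(s)=\int_{G(\mathfrak o)}|f(g)|^s\,dg$, then $\operatorname{Re}s_0$ is a root of the $b$-function of $f$ of multiplicity at least $m$.*

Several ingredients are borrowed. The link between $f^s$ and Verma modules is due to Kashiwara and Gyoja, and its relation to Jantzen filtrations appears in [BB]. We use Jantzen's determinant formula and filtration [Ja]. The vanishing in Theorem 1.3 (1) is a form of irreducibility in the weakly fair range [Vo]. The principal $\mathfrak{sl}_2$ of the dual Levi subalgebra enters in Section 7.2 as it does in [BK]. For a recent use of the F-method with nonabelian nilradical, see [DKP].

The new step is to discard modules of small growth on the Fourier side. After this, $\mathcal D(G)[s]f^{s+\mu}$ becomes, along each hyperplane of parameters, a scalar multiple of one module independent of $\mu$.

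Sections 2 and 3 set up the modules and the F-system. Section 4 computes the scalar just mentioned, and Section 5 deduces Theorems 1.1 and 1.5. Section 6 evaluates the exponents, and Section 7 contains the applications.

*Notation.* $\mathbb N=\{0,1,2,\dots\}$, $\mathbb N_+=\{1,2,\dots\}$, $d=\dim\mathfrak u$, and $P^-=LU^-$ is the opposite parabolic subgroup.

## 2. Verma modules and functions on the open cell

In this section we realize the Verma module and its dual inside one $\mathcal D(G)$-module.

Throughout Sections 2–5, the pair $(A,s)$ is one of the following:

* $A=\mathbb C[s_i:i\in I]$ and $s=\sum s_i\varpi_i$;
* $A=\mathbb C[t]$ and $s=t\nu$, with $\nu$ as in Corollary 1.2.

In both cases $\langle s,\beta^\vee\rangle$ is a nonzero linear form for every $\beta\in\Sigma(\mathfrak u)$. We write $K$ for the fraction field of $A$, and define $\mathcal B_\mu\subset A$ as before.

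### 2.1. Three submodules

The open cell $\Omega=U^-LU$ is the set where no $f_i$ vanishes, and $f^\mu(u^-lu)=l^\mu$. We put
$$\mathcal F:=A\otimes\mathcal O(\Omega)\,f^s .$$
This is a module over $A\otimes\mathcal D(G)$, and $\mathfrak g$ acts on it through $R$. For $\mu\in\Lambda^+$ we define $\mathfrak g$-submodules
$$\begin{aligned}M_\mu&:=A\cdot R(U(\mathfrak g))f^{s+\mu},\\ H_\mu&:=\{\phi f^{s+\mu}:\phi\in A\otimes\mathcal O(\Omega)\text{ is left }P^-\text{-invariant}\},\\ \mathcal L_\mu&:=A\cdot\mathcal D(G)f^{s+\mu}.\end{aligned}$$
Then $M_\mu\subset H_\mu$, and restriction to $U$ gives $H_\mu\simeq A\otimes\mathcal O(U)$.

For $v\in V_\mu$ let $w_v(g):=\langle v_\mu^*,gv\rangle$, and let $W_\mu$ be the space of these functions. They transform under $P^-$ on the left by the character $\mu$, and $R(X)w_v=w_{Xv}$. Hence $W_\mu H_0\subset H_\mu$. Moreover
$$\sum_a\langle ge_a^*,v_\mu\rangle\,w_{e_a}(g)=1,\tag{2.1}$$
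so $W_\mu$ generates the unit ideal of $\mathcal O(G)$.

**Lemma 2.1.** *We have $\mathcal O(G)M_\mu=\mathcal L_\mu$ and $\mathcal O(G)H_\mu=\mathcal F$.*

*Proof.* The first equality holds because $\mathcal D(G)=\mathcal O(G)R(U(\mathfrak g))$. For $\mu'\in\Lambda^+$, the module $H_\mu$ contains $W_{\mu'}f^{s+\mu-\mu'}$. By (2.1), $\mathcal O(G)H_\mu$ contains $f^{s+\mu-\mu'}$. These elements generate $\mathcal F$ over $A\otimes\mathcal O(G)$. ∎

### 2.2. The contravariant form

Let $\Delta_\eta(\lambda)$ be the determinant of the contravariant form on the weight space of $M(\lambda)$ of weight $\lambda-\eta$, taken in a fixed basis of $U(\mathfrak u^-)$. The module $M(\lambda)$ is simple if and only if no $\Delta_\eta(\lambda)$ vanishes. We write
$$\chi_L(\xi):=\frac{\sum_{w\in W_L}\operatorname{sgn}(w)e^{w(\xi+\rho_L)}}{\sum_{w\in W_L}\operatorname{sgn}(w)e^{w\rho_L}},$$
where $W_L$ is the Weyl group of $L$. By Weyl's dimension formula, the virtual character $\chi_L(-k\beta)$ has dimension $p_\beta(k)$.

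**Fact 2.2** (Jantzen [Ja, Satz 2]). *Up to a nonzero constant,*
$$\Delta_\eta(\lambda)=\prod_{\beta\in\Sigma(\mathfrak u)}\prod_{k\ge1}\big(\langle\lambda+\rho,\beta^\vee\rangle-k\big)^{m(\beta,k,\eta)},$$
*where the integers $m(\beta,k,\eta)$ are defined by*
$$\sum_\eta m(\beta,k,\eta)e^{-\eta}=\chi_L(-k\beta)\prod_{\beta'\in\Sigma(\mathfrak u)}(1-e^{-\beta'})^{-1}.$$

The function $f^{s+\mu}$ transforms under $\mathfrak p$ by $s+\mu$. Hence there is a $\mathfrak g$-map from $A\otimes U(\mathfrak u^-)=M(s+\mu)$ to $H_\mu$ with image $M_\mu$.

The pairing $(Y,\phi)\mapsto(R(Y)\phi)(e)$ between $A\otimes U(\mathfrak u)$ and $H_\mu$ is perfect on each weight space. It turns our map into the contravariant form. So the determinant of the map on the weight space $s+\mu-\eta$ is $\Delta_\eta(s+\mu)$, up to a nonzero constant. This is a nonzero element of $A$, and therefore
$$M(s+\mu)\simeq M_\mu,\qquad K\otimes_A M_\mu=K\otimes_A H_\mu .\tag{2.2}$$
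From now on we identify $\mathbf 1$ with $f^{s+\mu}$.

## 3. The F-system for operators with values in $V_\mu^*$

We first solve the F-system over $K$ and convert its solutions into operators. We then record the property of the Fourier picture that controls denominators.

### 3.1. The F-system

Symmetrization identifies $U(\mathfrak u^-)$ with $S(\mathfrak u^-)=\operatorname{Pol}(\mathfrak u)$. Up to signs, this is the algebraic Fourier transform of the Verma module [KP]. A map $\psi$ as in (1.3) thus becomes a $V_\mu^*$-valued polynomial on $\mathfrak u$. For $X\in\mathfrak l$, equation (1.3) is an invariance condition. For $X\in\mathfrak u$, it is a differential equation with a scalar part and a matrix part.

**Lemma 3.1.** *The solutions of (1.3) with values in $K\otimes_AM_\mu$ are the maps*
$$v\mapsto b\,w_vf^s\qquad(b\in K).$$
*In particular, a solution with values in $M_\mu$ and with $\psi(v_\mu)=b\mathbf 1$ exists if and only if $b\,W_\mu f^s\subset M_\mu$.*

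*Proof.* These maps are solutions by the Leibniz rule and (2.2).

Let $\psi$ be any solution. If $v$ has weight $\mu-\eta$, then $\psi(v)$ has weight $s+\mu-\eta$. Hence $\psi(v_\mu)=b\mathbf 1$ for some $b\in K$, and $\psi(v)$ vanishes at $e$ when $\eta\neq0$.

After subtracting the above solution we may assume $b=0$. Then $(R(Y)\psi(v))(e)=\psi(Yv)(e)=0$ for all $Y\in U(\mathfrak u)$. Thus $\psi(v)$ vanishes on $U$, and $\psi=0$. ∎

### 3.2. Factorization identities

**Lemma 3.2.** *Let $\psi$ be a solution with values in $M_\mu$ and with $\psi(v_\mu)=b\mathbf 1$. Define $D$ from $\psi$ by (1.4). Then $D$ is a $G$-equivariant operator $\mathcal S_{s+\mu}\to\mathcal S_s\otimes V_\mu^*$ at every value of the parameter, and*
$$\langle D\varphi,gv_\mu\rangle=b\varphi,\qquad Df^{s+\mu}=bf^sv_\mu^* .$$
*In particular, $b\in\mathcal B_\mu$.*

*Proof.* For $\varphi\in\mathcal S_{s+\mu}$ and $m=Y\mathbf 1$, the function $R(Y)\varphi$ depends only on $m$. We denote it by $R(m)\varphi$. For $X\in\mathfrak p$, equation (1.3) gives
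$$R(X)D\varphi=s(X)D\varphi+\sum_a\Big(R(\psi(Xe_a))\varphi\cdot ge_a^*+R(\psi(e_a))\varphi\cdot gXe_a^*\Big).$$
The last sum vanishes because $\sum e_a\otimes e_a^*$ is invariant. Equivariance holds because $R$ commutes with left translations.

Pairing $D\varphi$ with $gv_\mu$ gives $R(\psi(v_\mu))\varphi=b\varphi$. By Lemma 3.1,
$$Df^{s+\mu}=bf^s\sum_a\langle v_\mu^*,ge_a\rangle ge_a^*=bf^sv_\mu^* .$$
Finally, the operator $\sum_a\langle ge_a^*,v_\mu\rangle R(Y_a)$ belongs to $A\otimes\mathcal D(G)$ and sends $f^{s+\mu}$ to $bf^s$. ∎

### 3.3. Negligible modules

Fix $\ell\in A$ of degree one. Let $A_\ell$ be the localization of $A$ at the prime ideal $(\ell)$. Taking $\ell$ as one of the coordinates, we have $A_\ell=\kappa[\ell]_{(\ell)}$, where $\kappa$ is the field of rational functions in the other coordinates.

**Definition 3.3.** An $A_\ell\otimes U(\mathfrak g)$-module is *negligible* if each element is killed by a power of $\ell$, and each finitely generated submodule has Gelfand–Kirillov dimension less than $d$ over $\kappa\otimes U(\mathfrak g)$.

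We put $\overline M:=(A_\ell\otimes_AM_\mu)/\ell$. This is a scalar generalized Verma module over $\kappa$.

**Lemma 3.4.**

1. *Submodules, quotients, extensions and sums of negligible modules are negligible.*
2. *If $E$ is negligible and $V$ is a union of finite-dimensional $\mathfrak g$-modules, then $V\otimes_{\mathbb C}E$ is negligible.*
3. *No nonzero submodule of $\overline M$ is negligible. Every proper quotient of $\overline M$ is negligible.*

*Proof.* (1) Enveloping algebras are Noetherian, and Gelfand–Kirillov dimension is exact on their finitely generated modules [KL, Ch. 7].

(2) We may assume that $V$ is finite-dimensional and that $E$ is generated by a finite-dimensional $\kappa$-subspace $E'$. By induction on $k$,
$$U_k(\mathfrak g)(V\otimes E')=V\otimes U_k(\mathfrak g)E',$$
where $U_k$ is the standard filtration. So $V\otimes E$ has the same order of growth as $E$.

(3) In the Fourier picture, $\overline M$ is the space of polynomials in $d$ variables over $\kappa$. The subspace $U_k(\mathfrak g)\mathbf 1$ consists of those of degree at most $k$.

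Let $m\ne0$ have degree $a$. On top-degree parts $U(\mathfrak u^-)$ acts by multiplication, and a polynomial ring is a domain. Hence $U_k(\mathfrak u^-)m$ has dimension $\binom{k+d}{d}$, and the submodule generated by $m$ is not negligible. The growth of the quotient by this submodule is at most
$$\binom{k+d}{d}-\binom{k-a+d}{d}=O(k^{d-1}).\qquad∎$$

## 4. The Verma module and its dual along a hyperplane

We keep $\ell$ fixed. In this section and in Sections 5.1–5.2, all modules are localized at $(\ell)$ without change of notation. We set
$$n_\ell(\mu):=\sum p_\beta(k),\tag{4.1}$$
where the sum runs over the pairs $(\beta,k)\in\Sigma(\mathfrak u)\times\mathbb N_+$ with $\langle s+\mu+\rho,\beta^\vee\rangle-k\in\mathbb C^\times\ell$. There is at most one $k$ for each $\beta$.

**Proposition 4.1.** *Let $n=n_\ell(\mu)$. Then $n\in\mathbb N$, and the following hold.*

1. *$n=0$ if and only if $\ell$ divides none of the $\Delta_\eta(s+\mu)$.*
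2. *$\ell^nH_\mu\subset M_\mu$, and $M_\mu/\ell^nH_\mu$ is negligible.*
3. *$H_\mu/\ell H_\mu$ is not negligible.*

*Proof.* For $i\ge0$ let $E_i$ be the image of $M_\mu\cap\ell^iH_\mu$ in $\overline M$. These submodules form the Jantzen filtration, and $E_0=\overline M$.

Apply the theory of elementary divisors to the inclusion $M_\mu\subset H_\mu$ on the weight space $s+\mu-\eta$. The dimension of that weight space of $E_i$ is the number of elementary divisors divisible by $\ell^i$. The sum of these dimensions over $i\ge1$ is therefore $\operatorname{ord}_\ell\Delta_\eta(s+\mu)$. Omitting the factor $e^{s+\mu}$ from characters, we obtain from Fact 2.2
$$\sum_{i\ge1}\operatorname{ch}E_i=\Big(\sum\chi_L(-k\beta)\Big)\prod_{\beta'\in\Sigma(\mathfrak u)}(1-e^{-\beta'})^{-1},\tag{4.2}$$
with the same pairs $(\beta,k)$ as in (4.1).

Let $|\eta|$ be the sum of the coefficients of the $\alpha_i$ $(i\in I)$ in $\eta$. It is $W_L$-invariant. Substitute $e^{-\eta}\mapsto z^{|\eta|}$ with $0<z<1$, and write $h_i(z)$ for the value of $\operatorname{ch}E_i$. Since $h_0(z)=\prod_{\beta\in\Sigma(\mathfrak u)}(1-z^{|\beta|})^{-1}$, equation (4.2) becomes
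$$\sum_{i\ge1}\frac{h_i(z)}{h_0(z)}=\sum p_\beta(k)\,z^{k|\beta|}.\tag{4.3}$$

Suppose $E_i\neq0$. A nonzero weight vector of $E_i$ generates a free $U(\mathfrak u^-)$-module. Hence $z^ah_0\le h_i\le h_0$ for some $a$, and $h_i/h_0\to1$ as $z\uparrow1$.

The terms on the left of (4.3) are nonnegative, and the right side tends to $n$. It follows that exactly $n$ of the modules $E_1,E_2,\dots$ are nonzero. Thus $n\in\mathbb N$, and $n$ is the largest exponent of $\ell$ among all the elementary divisors. This proves (1) and the inclusion in (2).

Put $Q=M_\mu/\ell^nH_\mu$. Then $Q/\ell Q=\overline M/E_n$ with $E_n\ne0$, so $Q/\ell Q$ is negligible by Lemma 3.4 (3). Since $\ell^nQ=0$, the module $Q$ is a finite extension of quotients of $Q/\ell Q$. This proves (2).

Finally, multiplication by $\ell^n$ induces a surjection $H_\mu/\ell H_\mu\to E_n$. Since $E_n$ is not negligible, (3) follows. ∎

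## 5. Solutions to Problems A and B

We bound the generator of $\mathcal B_\mu$ from both sides. Fix $\mu$, and put
$$e_\ell:=n_\ell(\mu)-n_\ell(0).$$

### 5.1. Polynomial solutions of the F-system

**Proposition 5.1.** *We have $\ell^{e_\ell}W_\mu f^s\subset M_\mu$ and $e_\ell\ge0$.*

*Proof.* Consider the $\mathfrak g$-submodules
$$N:=W_\mu M_0,\qquad N':=\ell^{n_\ell(0)}W_\mu H_0$$
of $H_\mu$. By Proposition 4.1 (2) we have $N'\subset N$. The module $N/N'$ is a quotient of $W_\mu\otimes(M_0/\ell^{n_\ell(0)}H_0)$, so it is negligible by Lemma 3.4 (2).

On the other hand,
$$\ell^{e_\ell}N'\subset\ell^{n_\ell(\mu)}H_\mu\subset M_\mu .$$
Hence the image of $\ell^{e_\ell}N$ in $(K\otimes_AM_\mu)/M_\mu$ is negligible.

Every nonzero submodule of $(K\otimes_AM_\mu)/M_\mu$ meets $\ell^{-1}M_\mu/M_\mu\simeq\overline M$ nontrivially. By Lemma 3.4 (3), the image is zero. Thus $\ell^{e_\ell}N\subset M_\mu$.

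Since $N\supset W_\mu f^s$, the first assertion follows. Since $W_\mu f^s$ contains the basis vector $\mathbf 1$ of the free module $M_\mu$, we have $e_\ell\ge0$. ∎

### 5.2. Minimality among all differential operators

The next proposition concerns arbitrary elements of $A\otimes\mathcal D(G)$, with no equivariance assumed.

**Proposition 5.2.** *Every $b\in\mathcal B_\mu$ is divisible by $\ell^{e_\ell}$.*

*Proof.* Multiply the inclusion of Proposition 4.1 (2) by $\mathcal O(G)$. By Lemma 2.1, for every $\mu'\in\Lambda^+$ we get
$$\ell^{n_\ell(\mu')}\mathcal F\subset\mathcal L_{\mu'} .$$
The quotient is a quotient of $\mathcal O(G)\otimes(M_{\mu'}/\ell^{n_\ell(\mu')}H_{\mu'})$. Since $\mathcal O(G)$ is a union of finite-dimensional $\mathfrak g$-modules,
$$\mathcal L_{\mu'}/\ell^{n_\ell(\mu')}\mathcal F\ \text{ is negligible.}\tag{5.1}$$

Let $0\neq b\in\mathcal B_\mu$ and $a=\operatorname{ord}_\ell b$. Then $\ell^a\mathcal L_0\subset\mathcal L_\mu$, and hence
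$$\ell^{a+n_\ell(0)}\mathcal F\subset\mathcal L_\mu .$$
Suppose $a<e_\ell$. Then $\mathcal L_\mu$ contains $\ell^{n_\ell(\mu)-1}\mathcal F$. By (5.1), the module
$$\ell^{n_\ell(\mu)-1}\mathcal F/\ell^{n_\ell(\mu)}\mathcal F\simeq\mathcal F/\ell\mathcal F$$
is negligible.

However, $H_\mu$ is a direct summand of $\mathcal F$ as an $A_\ell$-module. So $H_\mu/\ell H_\mu$ is a submodule of $\mathcal F/\ell\mathcal F$, contradicting Proposition 4.1 (3). ∎

### 5.3. Proof of Theorems 1.1, 1.5 and Corollary 1.2

We return to modules over $A$. An irreducible polynomial $\ell$ of degree greater than one divides no $\Delta_\eta(s+\mu)$, by Fact 2.2. Hence $M_\mu$ and $H_\mu$ agree after localization at such an $\ell$, and Propositions 5.1 and 5.2 hold trivially with $e_\ell:=0$.

By (2.2), there is $b\ne0$ in $A$ with $bW_\mu f^s\subset M_\mu$. It lies in $\mathcal B_\mu$ by Lemmas 3.1 and 3.2. Proposition 5.2 then shows that almost all $e_\ell$ vanish. So
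$$\tilde b:=\prod_\ell\ell^{e_\ell}$$
is a polynomial, where $\ell$ runs over the irreducible polynomials up to constants. It divides every element of $\mathcal B_\mu$.

By Proposition 5.1, the coordinates of the elements of $\tilde b\,W_\mu f^s$ in an $A$-basis of $M_\mu$ lie in $\bigcap_\ell A_\ell=A$. Hence $\tilde b\,W_\mu f^s\subset M_\mu$. Combining this with Lemmas 3.1 and 3.2, we obtain, for $b\in A$,
$$\tilde b\mid b\ \Longrightarrow\ bW_\mu f^s\subset M_\mu\ \Longrightarrow\ b\in\mathcal B_\mu\ \Longrightarrow\ \tilde b\mid b .\tag{5.2}$$

*Proof of Theorem 1.1.* Take $A=\mathbb C[s_i:i\in I]$. For $\ell=\langle s+\rho_{\mathfrak u},\gamma\rangle-y$, comparison of (1.1) and (4.1) gives $n_\ell(\mu)=n_\gamma(y+\langle\mu,\gamma\rangle)$. For $\ell$ not proportional to such a form, $n_\ell(\mu)=0$. Thus $\tilde b$ is a constant multiple of $b_\mu$. The theorem follows from (5.2) and Lemma 3.1. ∎

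*Proof of Theorem 1.5.* Lemma 3.1 and Theorem 1.1 show that the solutions are exactly the polynomial multiples of
$$\psi_\mu(v)=b_\mu w_vf^s .$$
If its coefficients had a nonconstant common factor, division by it would give a solution which is not such a multiple. The remaining assertions are Lemma 3.2. ∎

*Proof of Corollary 1.2.* Take $A=\mathbb C[t]$ and $\mu=\nu$. For $\ell=t-t_0$, formula (4.1) gives
$$e_\ell=\sum_\gamma\Big(n_\gamma(\langle t_0\nu+\nu+\rho_{\mathfrak u},\gamma\rangle)-n_\gamma(\langle t_0\nu+\rho_{\mathfrak u},\gamma\rangle)\Big).$$
Since $\langle\nu,\gamma\rangle>0$ for all $\gamma$, this is the order of $b_\nu(t\nu)$ at $t_0$. Now apply (5.2). ∎

## 6. Evaluation of the exponents

In this section we prove Theorem 1.3 and work out Example 1.4.

### 6.1. Proof of Theorem 1.3

**Lemma 6.1.** *If $y\in\mathbb Q$ and $n_\gamma(y)\ne0$, then $y>0$.*

*Proof.* By Proposition 4.1 (1), some $\Delta_\eta$ vanishes on the hyperplane
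$$\Pi=\{\lambda:\langle\lambda+\rho_{\mathfrak u},\gamma\rangle=y\}.$$
For each $\lambda\in\Pi$, the module $M(\lambda)$ then has a $\mathfrak b$-singular vector of some weight $\lambda-\eta'\neq\lambda$, where $\eta-\eta'$ is a sum of positive roots. Only finitely many $\eta'$ can occur.

Decompose $\eta'=\eta_{\mathfrak a}-\xi$ orthogonally, with $\eta_{\mathfrak a}\in\mathfrak a^*$ and $\xi$ in the span of $\Sigma_L^+$. Since $\eta'$ is a nonempty sum of roots of $\mathfrak u$, the numbers $(\varpi_i,\eta_{\mathfrak a})$ are nonnegative and not all zero. Since $M(\lambda)$ is locally $\mathfrak l$-finite, $\xi$ is dominant for $L$. Equality of the Casimir eigenvalues for $\lambda$ and $\lambda-\eta'$ reads
$$2(\lambda+\rho_{\mathfrak u},\eta_{\mathfrak a})=(\eta_{\mathfrak a},\eta_{\mathfrak a})+(\xi,\xi+2\rho_L),\tag{6.1}$$
and the right side is positive.

Thus $\Pi$ is covered by finitely many hyperplanes (6.1), and equals one of them. For that one, $(\,\cdot\,,\eta_{\mathfrak a})$ is a positive multiple of $\gamma$. Hence $y>0$. ∎

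**Lemma 6.2.** *We have $\tau_\gamma(y)=n_\gamma(y)+\sigma_\gamma(y)+n_\gamma(-y)$ and $\tau_\gamma(y+1)=\tau_\gamma(y)$.*

*Proof.* Let $w$ be the longest element of $W_L$. It permutes $\Sigma_\gamma$ and preserves $j_\beta$. Since $w\rho_L=-\rho_L$ and $-w$ permutes $\Sigma_L^+$, we have
$$k_{w\beta}(-y)=-k_\beta(y),\qquad p_{w\beta}(-k)=p_\beta(k).$$
The terms of $\tau_\gamma(y)$ with $k_\beta(y)<0$ therefore add up to $n_\gamma(-y)$. As $p_\beta(0)=1$, the first identity follows.

The set $\{\beta\in\Sigma_\gamma:k_\beta(y)\in\mathbb Z\}$ is unchanged by $y\mapsto y+1$. So $a\mapsto\tau_\gamma(y+a)$ is a polynomial function on $\mathbb Z$. For large $a$ it equals $n_\gamma(y+a)$. Choose $\mu$ with $\langle\mu,\gamma\rangle>0$. By the finiteness in Theorem 1.1, this polynomial is periodic for large $a$, with period $\langle\mu,\gamma\rangle$. Hence it is constant. ∎

The two lemmas give Theorem 1.3 (1). If $P$ is maximal, then $\langle\varpi,\gamma\rangle=1$ and $e(y)=n(y+1)-n(y)$. This gives (2). ∎

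### 6.2. Two computations

*The case $G_2/P_2$.* Here $c=\frac32$ and $p_\beta(k)=1-k\langle\beta,\alpha_1^\vee\rangle$. The five roots of $\mathfrak u$ give the following data.

| $\beta$ | $\alpha_2$ | $3\alpha_1+\alpha_2$ | $3\alpha_1+2\alpha_2$ | $\alpha_1+\alpha_2$ | $2\alpha_1+\alpha_2$ |
|---|---|---|---|---|---|
| $k_\beta(y)$ | $y-\frac12$ | $y+\frac12$ | $2y$ | $3y-\frac12$ | $3y+\frac12$ |
| $p_\beta(k)$ | $1+3k$ | $1-3k$ | $1$ | $1+k$ | $1-k$ |

We find $\tau=1$ on the classes of $0,\frac12,\pm\frac16$ modulo $\mathbb Z$, and $\tau=0$ elsewhere. For $y\ge0$ we have $\sigma(y)=1$ at $y=0,\frac16,\frac12$, and $\sigma(y)=0$ otherwise. Hence $e(y)=1$ for $y=\frac12,\frac16,0,-\frac16$, and $e(y)=0$ otherwise.

*The case $E_6/P_3$.* Here $L$ has type $A_1\times A_4$ and $c=\frac92$. The roots with $j_\beta=1$ are the weights of $\mathbb C^2\otimes\Lambda^2\mathbb C^5$. On them $\langle\rho_L,\beta^\vee\rangle$ takes the values $\pm\frac12,\pm\frac32,\pm\frac52,\pm\frac72$ with multiplicities $4,3,2,1$. On the five roots with $j_\beta=2$ it takes the values $0,\pm1,\pm2$.

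So $\tau$ is supported on $\frac12\mathbb Z$. The nonzero values of $\sigma$ for $y\geq 0$ are
$$\sigma(0)=1,\quad\sigma(\tfrac12)=5,\quad\sigma(1)=1,\quad\sigma(\tfrac32)=3,\quad\sigma(\tfrac52)=2,\quad\sigma(\tfrac72)=1 .$$

It remains to find $e(-\frac12)=n(\frac12)$. Normalize the roots to have squared length $2$, so that $(\varpi_3,\varpi_3)=\frac{10}3$. At $y=\frac12$, equation (6.1) reads
$$(\xi,\xi+2\rho_L)=m-\tfrac3{10}m^2,\qquad m=|\eta'|\in\mathbb N_+ .$$
The right side is nonzero and less than $1$. The left side is $0$ or at least $\frac32$. Hence $n(\frac12)=0$, and Theorem 1.3 gives the polynomial in Example 1.4.

## 7. Applications

### 7.1. Proof of Theorem 1.6

Put $y_\gamma=\langle\lambda+\rho_{\mathfrak u},\gamma\rangle$. By Fact 2.2 and Proposition 4.1 (1), the module $M(\lambda)$ is simple if and only if $n_\gamma(y_\gamma)=0$ for all $\gamma$. By (1.2), we have $b_\mu(\lambda-\mu)\ne0$ if and only if
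$$n_\gamma(y_\gamma)=n_\gamma(y_\gamma-\langle\mu,\gamma\rangle)\qquad\text{for all }\gamma .\tag{7.1}$$
Proposition 4.1 and Theorem 1.1 give
$$0\le n_\gamma(y_\gamma-\langle\mu,\gamma\rangle)\le n_\gamma(y_\gamma).$$
So simplicity implies (7.1) for every $\mu$.

Conversely, take $\mu$ with all coefficients large. Then the right side of (7.1) vanishes by Lemma 6.1, so (7.1) implies simplicity. ∎

### 7.2. Proof of Theorem 1.7

Let $q$ be the cardinality of the residue field. Parametrize $G(\mathfrak o)/B(\mathfrak o)$, up to a null set, by the maximal unipotent subgroup opposite to $B$. In the Iwasawa decomposition $x=k(x)a(x)x'$ of an element of this subgroup, the equality $f(x)=1$ gives $|f(k(x))|=|a(x)^\varpi|^{-1}$.

Therefore $Z(s)$ is a constant multiple of $\int|a(x)^{\varpi}|^{-s}|a(x)^{2\rho}|^{-1}dx$. The Gindikin–Karpelevich formula [Ca, Theorem 3.1] evaluates this integral:
$$Z(s)=C\prod_{\beta\in\Sigma(\mathfrak u)}\frac{1-q^{-1-k_\beta(s+c)}}{1-q^{-k_\beta(s+c)}},\qquad C\neq0 .\tag{7.2}$$

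Let $\sigma_j(r)$ be the number of $\beta\in\Sigma(\mathfrak u)$ with $j_\beta=j$ and $\langle\rho_L,\beta^\vee\rangle=r$. The corresponding coroots are the weights of a module for the dual Levi subalgebra. The element $2\rho_L$ is the neutral element of a principal $\mathfrak{sl}_2$-triple in that subalgebra. Hence $\sigma_j$ is even and supported on $\frac12\mathbb Z$, and
$$\sigma_j(r)\ge\sigma_j(r+1)\quad(r\ge0),\qquad\sigma_j(r)\le\sigma_j(r+1)\quad(r<0).\tag{7.3}$$

Put $y=\operatorname{Re}s_0+c$. By (7.2) and the evenness of $\sigma_j$, the order of the pole at $s_0$ is
$$m=\sum_{j}{}'\big(\sigma_j(jy)-\sigma_j(jy+1)\big),$$
where the sum runs over the $j$ with $q^{\,j(s_0-\operatorname{Re}s_0)}=1$. Since $m>0$, (7.3) forces $y\ge0$. Using (7.3) again, we obtain
$$m\le\sum_{j\ge1}\big(\sigma_j(jy)-\sigma_j(jy+j)\big)=\sigma(y)-\sigma(y+1).$$
By Theorem 1.3 (2), the right side is the multiplicity of $\operatorname{Re}s_0$ as a root of the $b$-function. ∎
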